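# The Carleson–Jones–Kraetzer bound and the dimension of harmonic measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a monotonicity formula for nonnegative subharmonic functions in every dimension. In the plane it gives the conjectured upper bound $2-1/\alpha$ for the dimension spectrum of harmonic measure, for $\alpha\ge1$ and arbitrary domains. It also gives the exponent $1/4$ in Littlewood's problem on polynomials. In $\mathbb R^3$ it shows that harmonic measure has dimension at most $27/13$. A second argument shows that the universal integral means spectrum satisfies $\mathsf B(t)<t^2/4$ for $0<|t|<2$. Thus the coefficient estimate conjectured by Carleson and Jones is true, but its exponent is not sharp.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a domain that has a Green function, let $\omega$ be its harmonic measure, and put
$$d_\omega(x)=\liminf_{r\to0}\frac{\log\omega(B(x,r))}{\log r}.$$
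Azzam, Mourgoglou and Tolsa [1] built their counterexample to the higher-dimensional F. and M. Riesz theorem from points where $d_\omega\ne n-1$. We study the underlying question of how large the level sets of $d_\omega$ can be.

### Previous results

**The plane.** Harmonic measure has dimension at most $1$ (Jones–Wolff [12]). The finer conjectures concern $\mathsf B(t)$, the infimum of the $\beta$ for which every bounded univalent $f$ on $\mathbb D$ satisfies
$$\int_0^{2\pi}|f'(re^{i\theta})|^t\,d\theta=O((1-r)^{-\beta}).$$
Carleson and Jones [8] showed that $\mathsf B(1)-1$ is the optimal exponent for the decay of the coefficients of such functions, and conjectured that $\mathsf B(1)=1/4$. Kraetzer [14] conjectured that $\mathsf B(t)=t^2/4$ for $|t|\le2$. In Makarov's formalism [16], this corresponds to the maximal dimension $2-1/\alpha$ for the set where $\omega$ has local dimension $\alpha$.

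Jones and Makarov [11] proved a bound $2-c/\alpha$ for simply connected domains. The best bounds known to me at $t=1$ are $0.23<\mathsf B(1)\le0.46$, due to Beliaev–Smirnov [4] and Hedenmalm–Shimorin [10]. As I recall them, the recent preprints [17] prove Brennan's conjecture $\mathsf B(-2)=1$ and the inequality $\mathsf B(-1)<1/4$. I claim no novelty at those two exponents. For multiply connected domains, a reduction to the simply connected case is known for polynomial Julia sets [5], and a general reduction was announced by Binder and Jones.

Littlewood asked for the growth of $\int_{\mathbb D}|P'|/(1+|P|^2)$ over polynomials of degree $N$. The trivial bound is $CN^{1/2}$, and Lewis and Wu [15] lowered the exponent. Beliaev and Smirnov [3] identified the optimal exponent with $\mathsf B(1)$, using the Binder–Jones reduction.

**Higher dimensions.** Bourgain [6] proved that the dimension of $\omega$ is bounded away from $n$, and Wolff [18] showed that it can exceed $n-1$. Colbrook and Sadeghi [9] recently obtained the upper bounds $102/49$ in $\mathbb R^3$ and $n-1+e^{-2}$ in general. Badger and Jain [2] obtained $3.099$ in $\mathbb R^4$, $4.107$ in $\mathbb R^5$, and $n-1+e^{-2}-\delta$ in general, with a non-explicit $\delta>0$.

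### New results

**Theorem 1.** For every planar domain with a Green function and every $\alpha\ge1$,
$$\dim_H\{x:d_\omega(x)\le\alpha\}\le2-\frac1\alpha .$$

For example, if a Riemann map onto $\Omega$ is $\eta$-Hölder, then $d_\omega\le1/\eta$ on $\partial\Omega$. Hence $\dim_H\partial\Omega\le2-\eta$.

**Theorem 2.** We have $\mathsf B(t)<t^2/4$ whenever $0<|t|<2$. In particular, there is an absolute $\delta>0$ such that every bounded univalent function $\sum a_jz^j$ has $a_j=O(j^{-3/4-\delta})$.

Together with [4], this gives $0.23<\mathsf B(1)<0.25$.

**Theorem 3.** There is an absolute constant $C$ such that every polynomial $P$ of degree $N\ge1$ satisfies
$$\int_{\mathbb D}\frac{|P'|}{1+|P|^2}\,dA\le CN^{1/4}.$$

**Theorem 4.** For $n\ge3$, harmonic measure on any domain in $\mathbb R^n$ is carried by a set of Hausdorff dimension at most
$$D_n=\frac{(n-1)(n-2)}{n-2-(1-2/n)^n}.$$

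The values $D_3=27/13=2.0769\ldots$, $D_4=96/31=3.0967\ldots$ and $D_5=4.1064\ldots$ improve the computer-assisted bounds above. Since $D_n-(n-1)\to e^{-2}$, the non-explicit bound of [2] is stronger for sufficiently large $n$. We do not determine the exact optimal exponents in these problems.

Theorems 1, 3 and 4 follow from one packing inequality. Write $m=n-2$, $B_R=B(0,R)$, and
$$M(x,r)=\max_{\overline B(x,r)}u .$$

**Definition.** A pair $(t,a)$ with $0<t<n$ and $a>0$ is *admissible* if for every $K\ge2$ there is $C$ with the following property. Let $u$ be subharmonic in $B_3$ with $0\le u\le1$, and let $0<\lambda\le1$. If $B(x_i,\rho_i)$ are disjoint balls with $B(x_i,K\rho_i)\subset B_2$ and
$$M(x_i,\rho_i)\le\lambda\rho_i^{-m},\qquad M(x_i,K\rho_i)\ge2\lambda\rho_i^{-m},\tag{1}$$
then $\sum_i\rho_i^t\le C\lambda^{-a}$.

**Theorem 5.**

(a) If $n=2$, then $(t,(1-t/2)^2)$ is admissible for $0<t<2$.

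(b) If $n\ge3$ and $d>D_n$, then $(t,1-t/d)$ is admissible for all small $t>0$.

Maxima over balls also appear in [2, 9]. Our new tool is a monotonicity formula for the Legendre transform of $M$ with respect to the fundamental solution. The subharmonicity of this transform combines Caffarelli's variable-radius sup-convolution [7] with Kiselman's minimum principle [13].

The proof of Theorem 2, in Section 6, is independent. It compares the maxima and saddles of $y^k/|\varphi-\zeta|$, an idea I recall from [17]. No result of [17] is used.

## 2. Maxima over balls

Let $u$ be as in the definition. Replace it by $\max(u,|x|-2)$ in $B_3$ and by $|x|-2$ outside $B_3$. The new function is subharmonic in $\mathbb R^n$ and unchanged on $\overline B_2$. Moreover,
$$M(x,r)\ge(r-2)_+\quad\text{for all }x,\qquad M(x,r)=|x|+r-2\quad\text{for }|x|\ge3.\tag{2}$$
Put $\Gamma(r)=\log r$ if $n=2$, and $\Gamma(r)=-r^{-m}/m$ if $n\ge3$. Thus $\Gamma'(r)=r^{1-n}$.

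**Lemma 6.**

(a) $M$ is convex in $s=\Gamma(r)$ and locally Lipschitz on $\{r>0\}$. Also $|\nabla_xM|=\partial_rM$ almost everywhere.

(b) If $\rho>0$ and $\Gamma\circ\rho$ is affine on an open set, then $M(x,\rho(x))$ is subharmonic there.

*Proof.* (a) Convexity is Hadamard's three spheres theorem. Together with $M(x',r)\le M(x,r+|x-x'|)$, it gives the Lipschitz property and $|\nabla_xM|\le\partial_rM$.

The maximum is attained at some point $x+re$ with $|e|=1$. So $M(x+\tau e,r-\tau)\ge M(x,r)$ for $0<\tau<r$. Hence $e\cdot\nabla_xM\ge\partial_rM$ at points of differentiability.

(b) The mollifications of $u$ decrease to $u$, and their maxima on compact sets converge. We may therefore assume that $u$ is smooth. The hypothesis gives $\rho\Delta\rho=(n-1)|\nabla\rho|^2$.

Fix $x_0$. Choose coordinates so that the maximum is attained at $x_0+\rho(x_0)e_1$ and $\nabla\rho(x_0)=(b_1,b_2,0,\dots,0)$. At the maximum point, $\nabla u=ge_1$ with $g\ge0$. Let $c=|e_1+\nabla\rho(x_0)|$.

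Choose a smooth unit vector field $\nu$ near $x_0$, with $\nu(x_0)=e_1$, such that the rows of $\rho\,D\nu$ at $x_0$ are
$$0,\qquad(-b_2,b_1,0,\dots,0),\qquad(c-1)e_j\quad(3\le j\le n).$$
The differential of $T(x)=x+\rho(x)\nu(x)$ at $x_0$ is then $c$ times an orthogonal matrix. Since $|c-1|\le|\nabla\rho|$, we also have $\rho^2|D\nu|^2\le(n-1)|\nabla\rho|^2$ there. Using $e_1\cdot\Delta\nu=-|D\nu|^2$, we obtain at $x_0$
$$\Delta(u\circ T)=c^2(\Delta u)\circ T+g\,(\Delta\rho-\rho|D\nu|^2)\ge0 .$$
Thus the continuous function $M(x,\rho(x))$ is touched from below, at each point, by a smooth function whose Laplacian at that point is nonnegative. It is therefore subharmonic. ∎

For $0<\delta<1/2$, define
$$M_\delta(x,r)=\delta r+\iint M(x-x',\tau r)\,\eta_\delta(x')\,\tilde\eta_\delta(\tau)\,dx'\,d\tau .$$
Here $\eta_\delta$ is a radial mollifier supported in $B_\delta$, and $\tilde\eta_\delta$ is a mollifier supported in $(1,1+\delta)$.

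The function $M_\delta$ is smooth, $M_\delta\ge M$, and $|\nabla_xM_\delta|\le\partial_rM_\delta$. As $\delta\to0$, it converges to $M$ locally uniformly and in $W^{1,2}_{\rm loc}$. By Lemma 6(a),
$$(\partial_rM_\delta)^2-|\nabla_xM_\delta|^2\longrightarrow0\quad\text{in }L^1_{\rm loc}(\mathbb R^n\times(0,\infty)).\tag{3}$$

Write $H(x,s)=M_\delta(x,r)$ with $s=\Gamma(r)$. Note that $\Gamma(\tau r)$ is affine in $s$ and that $d^2r/ds^2>0$. Lemma 6 therefore gives $H_{ss}>0$ and
$$\Delta_xH+2b\cdot\nabla_xH_s+|b|^2H_{ss}\ge0\qquad\text{for all }b\in\mathbb R^n.\tag{4}$$

For $\lambda>0$, set
$$L(x,\lambda)=\min_{r>0}\,[M_\delta(x,r)-\lambda\Gamma(r)].$$
By (2) and strict convexity, there is a unique minimizer $r=r(x,\lambda)$. It is smooth, and it is increasing in $\lambda$. At this minimizer,
$$\partial_rM_\delta=\lambda r^{1-n},\qquad\nabla L=\nabla_xM_\delta,\qquad\partial_\lambda L=-\Gamma(r).\tag{5}$$
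Differentiating $H_s=\lambda$ gives $\nabla s=-\nabla_xH_s/H_{ss}$. Taking $b=\nabla s$ in (4) then yields
$$\Delta L=\Delta_xH-|\nabla_xH_s|^2/H_{ss}\ge0.\tag{6}$$
Finally, compare with the competitor $r=1$ and use (2). This gives, uniformly in $u$ and $\delta$,
$$0<c(\lambda_0)\le r(x,\lambda)\le C\qquad(|x|\le4,\ \lambda_0\le\lambda\le1),\tag{7}$$
where $C$ does not depend on $\lambda_0$.

## 3. The monotonicity formula

Fix $0<t<n$ and $a>0$. For functions of $y\ge0$, write $\mathcal Tf=tf+(1+my)f'$.

A *profile* is a triple $(\psi,A,Z)$ of continuous functions on $[0,\infty)$, smooth on $[0,y_0]$ and on $[y_0,\infty)$ for some $y_0$. With $F=A+Z$, it must satisfy the following conditions.

- **(P1)** $\psi\ge0$, $A\ge0$ and $Z>0$. Also $\psi(y)=O(y^\gamma)$ at infinity for some $\gamma<t+(n-1)(a-1)$.
- **(P2)** $\mathcal T\psi=2A$ and $\mathcal TF=nZ-mA$.
- **(P3)** $Q_0:=aZ-yZ'\ge0$ and $Q_1:=aF-yF'+\psi'-2A\ge0$.

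Derivatives at $y_0$ are taken from the right.

**Proposition 7.** If a profile exists, then $(t,a)$ is admissible.

*Proof.* **Step 1: the identity.** Let $D=\lambda\partial_\lambda$. With $r=r(x,\lambda)$, put
$$y=\frac{r^mM_\delta(x,r)}\lambda,\qquad\xi=\frac{r^{n-1}\nabla L}\lambda,\qquad\sigma=|\xi|^2\le1,\qquad w=\frac{Dr}r>0 .$$
From (5),
$$Dy=(1+my)w-y,\qquad r\nabla y=\xi+(1+my)\nabla r,\qquad D\xi=((n-1)w-1)\xi-\nabla r .$$
Define
$$\mathcal E=\lambda^ar^{t-n}\big(\sigma A(y)+Z(y)\big),\qquad\mathcal J=\lambda^{a-1}r^t\psi(y)\nabla L .$$
Both are locally Lipschitz. The chain rule applies almost everywhere, because the full gradient of $y$ vanishes almost everywhere on $\{y=y_0\}$. It gives
$$\begin{aligned}
\frac{D\mathcal E}{\lambda^ar^{t-n}}={}&(a+(t-n)w)(\sigma A+Z)+((1+my)w-y)(\sigma A'+Z')\\
&+2((n-1)w-1)\sigma A-2A\,\xi\cdot\nabla r,\\[3pt]
\frac{\operatorname{div}\mathcal J}{\lambda^ar^{t-n}}={}&\frac{r^n}\lambda\psi\,\Delta L+(\mathcal T\psi)\,\xi\cdot\nabla r+\sigma\psi' .
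\end{aligned}$$
Add these two lines. By (P2), the terms containing $\xi\cdot\nabla r$ cancel, and the coefficient of $w$ is
$$\sigma(\mathcal TA+mA)+\mathcal TZ-nZ=-(1-\sigma)(\mathcal TA+mA).$$
Hence
$$\frac{D\mathcal E+\operatorname{div}\mathcal J}{\lambda^ar^{t-n}}=\frac{r^n}\lambda\psi\,\Delta L+\sigma Q_1+(1-\sigma)Q_0-(1-\sigma)w(\mathcal TA+mA).\tag{8}$$
The first three terms on the right are nonnegative by (6), (P1) and (P3).

**Step 2: integration.** Fix $\lambda_0\in(0,1]$. We integrate $D\mathcal E+\operatorname{div}\mathcal J$ over $B_4\times[\lambda_0,1]$ against $dx\,d\lambda/\lambda$.

By (5) and (7), the quantities $y$, $r$, $1/r$ and $1/\partial_rM_\delta$ are bounded on this region independently of $\delta$. For fixed $x$ we have $w\,d\lambda/\lambda=dr/r$. So the contribution of the last term in (8) is at most
$$C(\lambda_0)\int_{B_4}\int_{c(\lambda_0)}^{C}\big[(\partial_rM_\delta)^2-|\nabla_xM_\delta|^2\big]\,dr\,dx$$
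in absolute value. By (3), this tends to zero with $\delta$.

On $|x|=4$, (2) and (7) give $1\le\partial_rM_\delta\le2$ and $M_\delta\asymp1$. Thus $r^{n-1}\asymp\lambda$ and $y\asymp1/r$ there, and
$$|\mathcal J|\le C\lambda^{a-1+(t-\gamma)/(n-1)} .$$
The exponent is positive by (P1). So the total boundary flux is bounded independently of $\lambda_0$. Also $\mathcal E(x,1)\le C$ by (7). We conclude that
$$\limsup_{\delta\to0}\int_{B_4}\mathcal E(x,\lambda_0)\,dx\le C,\tag{9}$$
with $C$ independent of $u$ and $\lambda_0$.

**Step 3: packing.** It suffices to consider finitely many balls satisfying (1). Put $h_i=\lambda\rho_i^{-m}$. For small $\delta$ and $x\in B(x_i,\rho_i/2)$,
$$M_\delta(x,\rho_i/2)\le\tfrac32h_i,\qquad M_\delta(x,(K+1)\rho_i)\ge2h_i .$$
Choose $r'$ between these two radii with $M_\delta(x,r')=2h_i$. By convexity,
$$H_s(x,\Gamma(r'))\ge\frac{h_i/2}{\Gamma((K+1)\rho_i)-\Gamma(\rho_i/2)}=c_K\lambda,$$
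where $c_K\in(0,1]$ depends only on $K$ and $n$.

Take $\lambda_0=c_K\lambda$. Then $r(x,\lambda_0)\le r'\le(K+1)\rho_i$, and consequently $y(x,\lambda_0)\le2(K+1)^m/c_K$. Since $Z>0$ and $t<n$,
$$\mathcal E(x,\lambda_0)\ge c\,\lambda^a\rho_i^{t-n}\qquad\text{on }B(x_i,\rho_i/2).$$
Integrating over these disjoint balls and using (9) gives $\lambda^a\sum\rho_i^t\le C$. ∎

## 4. Proof of Theorem 5

### The plane

Let $a=(1-t/2)^2$ and $y_0=(2-t)/4$. For $y\ge y_0$, take
$$\psi=(y-y_0)^2e^{-ty},\qquad A=(y-y_0)e^{-ty},\qquad Z=\tfrac12e^{-ty}.$$
For $y\le y_0$, take $\psi=A=0$ and $Z=\frac12e^{-ty+2(y-y_0)}$.

Condition (P1) is clear, and (P2) follows from $\mathcal T(e^{-ty}f)=e^{-ty}f'$. For $y\le y_0$,
$$Q_0=Q_1=(a-(2-t)y)Z\ge0,$$
because $(2-t)y_0=a$. For $y\ge y_0$, we have $Q_0=(a+ty)Z>0$ and $F=(y+t/4)e^{-ty}$. Therefore
$$e^{ty}Q_1=(a+ty)(y+t/4)-y-t(y-y_0)^2=0 .$$
This proves (a).

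### Higher dimensions

Let $a=1-t/d$, $\varepsilon=t/m$ and $\theta=m/(n-1)$. We use the variable $z=1/(1+my)\in(0,1]$ and write a dot for $d/dz$. Then
$$\mathcal T(z^\varepsilon f)=-mz^{1+\varepsilon}\dot f,\qquad yf'=-z(1-z)\dot f.\tag{10}$$

For $1<\kappa<n-1$, let $z_0=2/(2+\theta\kappa)$, which lies in $(2/n,1)$. Define the positive, decreasing $C^1$ function
$$\phi(z)=\begin{cases}(1-z)^\kappa,&z\le z_0,\\(1-z_0)^\kappa(z/z_0)^{-2/\theta},&z\ge z_0.\end{cases}$$
The function $2\phi+\theta z\dot\phi$ is positive for $z<z_0$ and zero for $z\ge z_0$. Put
$$\chi(z)=\frac1m\int_z^1\big(2\phi(v)+\theta v\dot\phi(v)\big)\,dv,$$
$$\psi=z^\varepsilon\chi,\qquad F=z^{1+\varepsilon}\phi,\qquad Z=-\tfrac\theta2z^{2+\varepsilon}\dot\phi,\qquad A=F-Z .$$
Condition (P2) follows from (10). Condition (P1) holds with $\gamma=-t/m$, because $d>m$.

As $\kappa\uparrow n-1$,
$$m\chi(0)\longrightarrow\int_0^{2/n}(1-z)^{n-2}(2-nz)\,dz=\frac{1+(1-2/n)^n}{n-1}.$$
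Hence $1/m-\chi(0)\to1/D_n$. Fix $\kappa$ so that $1/m-\chi(0)>1/d$.

Using (10) and $\psi'=z(2A-t\psi)$, we compute
$$\frac{Q_1}{z^{1+\varepsilon}}=z\Big[\phi+\frac{(1-z)\dot\phi}{n-1}\Big]+t\Big[\Big(\frac{1-z}m-\frac1d\Big)\phi-\chi\Big].$$
Neither bracket depends on $t$. The first equals $(1-\frac\kappa{n-1})\phi$ for $z\le z_0$ and $\frac{nz-2}{mz}\phi$ for $z\ge z_0$, so it has a positive lower bound. The second is Lipschitz and positive at $z=0$, so it is at least $-Cz$. Thus $Q_1\ge0$ for small $t$.

For $z\ge z_0$ we have $Q_0=Q_1$. For $z\le z_0$,
$$Q_0/Z=a+(2+\varepsilon)(1-z)-(\kappa-1)z\ge a+2-(\kappa+1)z_0\ge a,$$
where the last step uses $\kappa\le n-1$. This proves (b). ∎

## 5. Proofs of Theorems 1, 3 and 4

**Lemma 8.** If $(t,a)$ is admissible and $\alpha\ge n-1$, then
$$\dim_H\{x:n-1\le d_\omega(x)\le\alpha\}\le\max(n-2,\ t+a\alpha).$$

*Proof.* Extend the Green function by zero and let $u$ be its upper semicontinuous regularization. Away from the pole, $u$ is nonnegative and subharmonic, and its Riesz measure is a constant multiple of $\omega$. It vanishes on $\partial\Omega$ outside a polar set, and polar sets have dimension at most $n-2$. After localizing and rescaling, we may assume that $0\le u\le1$ in $B_3$, and consider only points $x\in B_1$ with $u(x)=0$.

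By Jensen's formula, the mean of $u$ over $\partial B(x,r)$ is $c\int_0^r\omega(B(x,s))s^{1-n}\,ds$. This mean lies between $c'M(x,r/2)$ and $M(x,r)$. For the points in question, it follows that
$$\liminf_{r\to0}\frac{\log M(x,r)}{\log r}=d_\omega(x)-m\in[1,\alpha-m].\tag{11}$$

Fix $\alpha'>\alpha$ and put $M_j=M(x,16^{-j})$. There are arbitrarily large $i$ with $M_i\ge16^{-i(\alpha'-m)}$. For such an $i$, let $j\ge i$ be the first index with $M_{j+1}\le M_j/4$. It exists, since otherwise the lower limit in (11) would be at most $1/2$. We have
$$M_j\ge4^{i-j}M_i\ge16^{-j(\alpha'-m)}.$$
Let $\rho=16^{-j-1}$ and choose a power of two $h\in[M_j/4,M_j/2]$. Then $B(x,\rho)$ satisfies (1) with $K=16$ and $\lambda=h\rho^m\in[\rho^{\alpha'},1]$.

For each $j$ there are $O(j)$ possible values of $\lambda$. For each value, take a maximal disjoint family of such balls. By admissibility, the points $x$ that produce the index $j$ are covered by $Cj\rho^{-t-a\alpha'}$ balls of radius $2\rho$. Every $x$ produces infinitely many indices, so these points form a set of dimension at most $t+a\alpha'$. ∎

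We use three standard facts about a finite measure $\omega$:

- The set $\{d_\omega\le\alpha\}$ has dimension at most $\alpha$.
- A subset of $\{d_\omega>\alpha\}$ of dimension less than $\alpha$ is $\omega$-null.
- We have $d_\omega\le n$ at $\omega$-almost every point.

**Proof of Theorem 1.** The set $\{d_\omega\le1\}$ has dimension at most $1$. For $\alpha>1$, apply Theorem 5(a) and Lemma 8 with $t=2-2/\alpha$ and $a=\alpha^{-2}$. Then $t+a\alpha=2-1/\alpha$. ∎

**Proof of Theorem 4.** Let $\alpha>d>D_n$, and take $(t,a)$ from Theorem 5(b). Then $t+a\alpha=\alpha-t(\alpha/d-1)<\alpha$. Choose $\alpha_1,\alpha_2$ with $d<\alpha_1<\alpha<\alpha_2$ and $t+a\alpha_2<\alpha_1$.

By Lemma 8, the set $\{\alpha_1<d_\omega<\alpha_2\}$ has dimension less than $\alpha_1$, so it is $\omega$-null. Countably many such intervals cover $(D_n,\infty)$. Hence $\omega$ is carried by $\{d_\omega\le D_n\}$, which has dimension at most $D_n$. ∎

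**Proof of Theorem 3.** First let $f$ be holomorphic in $B_3$ with $|f|\le e^T$, where $T\ge1$. We claim that
$$\int_{\mathbb D\cap\{|f|\le1\}}|f'|\,dA\le CT^{1/4}.\tag{12}$$

For $x$ in the region of integration, let $R(x)$ be the largest radius $R\le1/5$ such that $|f|\le e$ on $B(x,R)$. Vitali's lemma gives disjoint discs $B(x_i,\rho_i)$, with $\rho_i=R(x_i)/10$, whose fivefold dilates cover the region. By Cauchy's estimate, the integral is at most $C\sum\rho_i$.

Only boundedly many of these discs have $R(x_i)=1/5$. For the others, the Schwarz lemma applied to $f-f(x_i)$ gives
$$\max_{\overline B(x_i,5R(x_i))}|f|\ge5(e-1)-1>e^2 .$$
These discs therefore satisfy (1) for $u=T^{-1}\log^+|f|$, with $\lambda=1/T$ and $K=50$. Theorem 5(a) with $t=1$ proves (12).

Let $\Phi_N$ be the supremum of the integral in (12) over polynomials of degree at most $N$. It is finite, by Cauchy–Schwarz and the area formula. Given such a polynomial $P$, with zeros $z_j$, put $e^T=\max_{\overline B_3}|P|$. If $T\le5N$, its integral is at most $CN^{1/4}$ by (12).

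Suppose instead that $T>5N$. Factoring $P$ gives
$$|P(z)|\ge e^T8^{-N}\prod_{|z_j|\le5}|z-z_j|\qquad(z\in\mathbb D).$$
By Cartan's lemma, the product is at least $(4e)^{-N}$ outside discs whose radii sum to at most $1/2$. Since $32e<e^5$, these discs cover $\mathbb D\cap\{|P|\le1\}$. By rescaling, a disc of radius $\rho$ contributes at most $\rho\,\Phi_N$.

Thus $\Phi_N\le\max(CN^{1/4},\Phi_N/2)$, and so $\Phi_N\le CN^{1/4}$. Applying this bound to $2^{-j}P$ gives
$$\int_{\mathbb D}\frac{|P'|}{1+|P|^2}\le\sum_{j\ge0}4^{1-j}\int_{\mathbb D\cap\{|P|\le2^j\}}|P'|\le8\Phi_N .\qquad∎$$

## 6. Proof of Theorem 2

The notation in this section is independent of Sections 2–5.

Let $\Sigma$ be the class of univalent functions $g(z)=z+O(1)$ on $|z|>1$. For $g\in\Sigma$, set $\varphi(w)=g(e^{-iw})$ on the cylinder $\{w=x+iy:y>0\}/2\pi\mathbb Z$. Put
$$I(y)=\int_0^{2\pi}|\varphi'(x+iy)|^t\,dx .$$
Given $0<|t|<2$, we find $\beta<t^2/4$ and $C$, depending only on $t$, such that
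$$I(y)\le Cy^{-\beta}\qquad(0<y<1).\tag{13}$$

This suffices. Indeed, if $f$ is bounded and univalent, then $g(z)=f'(0)/(f(1/z)-f(0))$ lies in $\Sigma$, and $|g'(z)|\asymp_f|f'(1/z)|$ near the unit circle. The coefficient estimate follows from the case $t=1$ by Cauchy's formula on $|z|=1-1/j$.

Replacing $g$ by $g(Rz)/R$ and later letting $R\downarrow1$, we may assume that $g$ is univalent across the unit circle. Put
$$p=2-t,\qquad k=1+\frac{\beta-1}p .$$
At $\beta=t^2/4$ we have $k=(2-t)/4\in(0,1)$. Restrict $\beta$ to an interval $[\beta_1,t^2/4]$, with $0<\beta_1<t^2/4$, on which $k$ stays in a compact subset of $(0,1)$. **All constants below are uniform in $g$ and in these $\beta$.**

Define
$$S=-iy\frac{\varphi''}{\varphi'},\qquad\Theta=\Big|S+k-\frac12\Big|^2-\frac14,\qquad d\nu=\mathbf 1_{\{y<1\}}\,y^{\beta-1}|\varphi'|^t\,dx\,dy .$$
The total mass $\|\nu\|$ is finite, since $\beta>0$. For $w_0=x_0+iy_0$ with $y_0\le1$, the function
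$$f_0(v)=\frac{\varphi(w_0+y_0v)-\varphi(w_0)}{y_0\varphi'(w_0)}\tag{14}$$
is normalized and univalent in $\mathbb D$. In particular, $S$ and $\Theta$ are uniformly bounded for $y\le1$. We also use the classical estimates
$$1-|z|^{-2}\le|g'(z)|\le(1-|z|^{-2})^{-1},\qquad\int_{\{y<1\}}|\varphi'|^2\le\pi e^2 .$$

**Step 1: a lower bound for $\int\Theta\,d\nu$.** Differentiation, together with $\Delta|\varphi'|^t=t^2|\varphi'|^t|\varphi''/\varphi'|^2$, gives
$$yI'=-t\int|\varphi'|^t\operatorname{Re}S\,dx,\qquad y^2I''=t^2\int|\varphi'|^t|S|^2\,dx .$$
Integrate by parts against $y^{\beta-1}$. The boundary terms vanish at $y=0$ and are bounded at $y=1$. Hence
$$\int\operatorname{Re}S\,d\nu=\frac\beta t\|\nu\|+O(1),\qquad\int|S|^2\,d\nu=\frac{\beta(\beta+1)}{t^2}\|\nu\|+O(1).$$
It follows that
$$\int\Theta\,d\nu=\Big[\frac\beta{t^2}-\frac14+\Big(\frac\beta t+k-\frac12\Big)^2\Big]\|\nu\|+O(1)\ge\Big(\frac\beta{t^2}-\frac14\Big)\|\nu\|-C.\tag{15}$$

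**Step 2: counting critical points.** For $\zeta\in\mathbb C$, let $V_\zeta(w)=y^k/|\varphi(w)-\zeta|$. Its critical points are the solutions of $G(w)=\zeta$, where
$$G=\varphi-\frac{iy}k\varphi' .$$
Direct differentiation gives three facts:

- The Jacobian of $G$ is $J=k^{-2}|\varphi'|^2\Theta$.
- The critical value at $w$ is $V(w):=ky^{k-1}/|\varphi'(w)|$.
- At a critical point, the Hessian of $\log V_\zeta$ has eigenvalues $ky^{-2}\big(-\frac12\pm|S+k-\frac12|\big)$.

So critical points with $\Theta<0$ are maxima, and those with $\Theta>0$ are saddles. Also $V<1$ for $y\ge1$, and
$$V^pJ\,dx\,dy=k^{p-2}\,\Theta\,d\nu\qquad\text{on }\{y<1\}.\tag{16}$$

Let $\zeta$ be a regular value of $G$ that does not lie on $\varphi(\{y=0\})$. By Sard's theorem, almost every $\zeta$ qualifies. Then $V_\zeta$ tends to zero at both ends of the cylinder. By univalence, it has at most one pole.

For a regular value $s>1$ of $V_\zeta$, every component of $\{V_\zeta>s\}$ is a disc. To see this, consider a Jordan curve in a component. If the curve is contractible, its interior lies in the component, because $\log V_\zeta$ is superharmonic. If it is not contractible, apply the maximum principle to $(g(z)-\zeta)/z$, which equals $1$ at infinity. This gives a point on the curve where $V_\zeta\le y^ke^{-y}<1$, a contradiction.

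By the Poincaré–Hopf theorem, each component satisfies
$$\#\text{maxima}-\#\text{saddles}+\#\text{poles}=1 .$$
Let $N_\zeta(s)$ be the number of components without a pole. Summing over the components gives
$$\#\{\text{maxima with }V>s\}-\#\{\text{saddles with }V>s\}=N_\zeta(s).\tag{17}$$

Fix $\eta>0$, and call a maximum $w_0$ *good* if $y_0<1$ and $\Theta(w_0)\le-\eta$. In the coordinate of (14),
$$\log V_\zeta(w_0+y_0v)=k\log(1+\operatorname{Im}v)-\log|f_0(v)+i/k|+\text{const}.$$
By Koebe's estimates, this function has uniformly bounded third derivatives on $|v|\le1/4$. At a good maximum, its Hessian at $0$ is at most $-k\eta$ times the identity.

Hence there is $c_\eta\in(0,1)$ with the following property. If $(1-c_\eta)V(w_0)<s<V(w_0)$, the component of $\{V_\zeta>s\}$ containing $w_0$ has no pole and no other critical point. Therefore
$$N_\zeta(s)\ge\#\{\text{good maxima with }(1-c_\eta)V<s<V\}.$$

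Insert this in (17) and integrate against $ps^{p-1}\,ds\,dA(\zeta)$ over $s>1$ and $\zeta\in\mathbb C$. The area formula for $G$ gives
$$-\int_{\{y<1\}}(V^p-1)_+\,J\ \ge\int_{\{y<1,\ \Theta\le-\eta\}}\Big[(V^p-1)_+-\big((1-c_\eta)^pV^p-1\big)_+\Big]|J| .$$
These integrals converge absolutely by (16). Replacing each $(X-1)_+$ by $X$ costs at most a multiple of $\int_{\{y<1\}}|J|\le C$. By (16), we obtain
$$-\int\Theta\,d\nu\ge c'_\eta\int_{\{\Theta\le-\eta\}}|\Theta|\,d\nu-C\qquad\text{with }c'_\eta>0.\tag{18}$$

**Step 3: $\Theta$ cannot be small on average.** Put $b=k-\frac12$ and $h=-if_0''/f_0'$. In the coordinate of (14),
$$\Theta=|b+(1+\operatorname{Im}v)\,h(v)|^2-\tfrac14 .$$
We claim that this cannot vanish identically near $0$ for any holomorphic $h$. If it did, polarization would give
$$(b+Yh(v))(b+Yq)=\tfrac14,\qquad Y=1+\frac{v-v'}{2i},\qquad q=\overline{h(\overline{v'})},$$
for all small $v$ and $v'$. For fixed $v'$, this says that
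$$h(v)=\frac{\frac14-b^2-bqY}{Y(b+qY)} .$$
Since $\frac14-b^2=k(1-k)\neq0$, the function $h$ is rational with a pole at $v'-2i$. This cannot hold for every small $v'$, which proves the claim.

The normalized univalent functions form a compact family. So the mean of $|\Theta|$ over each disc $|w-w_0|<y_0/4$, with $y_0<1/2$, has a uniform positive lower bound. By Koebe's distortion theorem, the density of $\nu$ on each such disc is comparable to its value at the center. Averaging over $w_0$ and using $\nu(\{y\ge1/2\})\le C$, we obtain
$$\int|\Theta|\,d\nu\ge c_0\|\nu\|-C\qquad\text{with }c_0>0.\tag{19}$$

**Step 4: conclusion.** By (18), $\int\Theta\,d\nu\le C$. Together with (19), this shows that the negative part of $\Theta$ has integral at least $\frac{c_0}2\|\nu\|-C$. With $\eta=c_0/4$, it follows that
$$\int_{\{\Theta\le-\eta\}}|\Theta|\,d\nu\ge\frac{c_0}4\|\nu\|-C .$$
Applying (18) again gives $\int\Theta\,d\nu\le-c_1\|\nu\|+C$, where $c_1>0$ depends only on $t$. Comparison with (15) yields
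$$\Big(c_1+\frac\beta{t^2}-\frac14\Big)\|\nu\|\le C .$$
Choose $\beta\in[\beta_1,t^2/4)$ so that the coefficient on the left is positive. Then $\|\nu\|\le C$. By Koebe's distortion theorem, $I(y')\asymp I(y)$ for $y/2\le y'\le y<1$. Hence $y^\beta I(y)\le C\|\nu\|\le C$, which is (13). ∎

## References

1. J. Azzam, M. Mourgoglou, X. Tolsa, *Singular sets for harmonic measure on locally flat domains with locally finite surface measure*, arXiv, January 2015.
2. M. Badger, R. Jain, *Universal dimension drop for harmonic measure*, arXiv:2612.15393.
3. D. Beliaev, S. Smirnov, *On Littlewood's constants*, Bull. London Math. Soc. 37 (2005).
4. D. Beliaev, S. Smirnov, *Random conformal snowflakes*, Ann. of Math. 172 (2010).
5. I. Binder, N. Makarov, S. Smirnov, *Harmonic measure and polynomial Julia sets*, Duke Math. J. 117 (2003).
6. J. Bourgain, *On the Hausdorff dimension of harmonic measure in higher dimension*, Invent. Math. 87 (1987).
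7. L. Caffarelli, *A Harnack inequality approach to the regularity of free boundaries, I*, Rev. Mat. Iberoamericana 3 (1987).
8. L. Carleson, P. Jones, *On coefficient problems for univalent functions and conformal dimension*, Duke Math. J. 66 (1992).
9. M. Colbrook, S. Sadeghi, *A dimension-independent gap for harmonic measure*, arXiv:2612.11001.
10. H. Hedenmalm, S. Shimorin, *Weighted Bergman spaces and the integral means spectrum of conformal mappings*, Duke Math. J. 127 (2005).
11. P. Jones, N. Makarov, *Density properties of harmonic measure*, Ann. of Math. 142 (1995).
12. P. Jones, T. Wolff, *Hausdorff dimension of harmonic measures in the plane*, Acta Math. 161 (1988).
13. C. Kiselman, *The partial Legendre transformation for plurisubharmonic functions*, Invent. Math. 49 (1978).
14. P. Kraetzer, *Experimental bounds for the universal integral means spectrum of conformal maps*, Complex Variables 31 (1996).
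15. J. Lewis, J.-M. Wu, *On conjectures of Arakelyan and Littlewood*, J. Analyse Math. 50 (1988).
16. N. Makarov, *Fine structure of harmonic measure*, St. Petersburg Math. J. 10 (1999).
17. OpenAI, preprints on Brennan's conjecture and on integral means at $t=-1$, 2026 (cited from memory).
18. T. Wolff, *Counterexamples with harmonic gradients in $\mathbb R^3$*, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton, 1995.
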